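\documentclass[11pt,a4paper]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{\theenumi)}
\newcommand{\Rl}{\mathbb R}
\newcommand{\Cl}{\mathbb C}
\newcommand{\Hil}{\mathscr H}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\dom}{{\rm dom}\,}

\title{Entanglement of Wedges and the Energy-Momentum Tensor\\
in Massive Two-Dimensional Quantum Field Theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
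\maketitle

\begin{abstract}
We prove a pointlike form of the quantum Noether theorem for the translations of massive
quantum field theories in two dimensions, given as nets of von Neumann algebras. No pointlike
field, Lagrangian or conformal symmetry is assumed. Our hypotheses are that the vacuum mutual
information of two opposite wedges grows at most logarithmically as they approach each other,
and that the algebras localized on light rays, which a priori may be trivial, are strongly
additive. The first hypothesis follows from modular nuclearity with a power-law bound.

We show that the theory then contains a conserved, covariant Wightman field $T_{\mu\nu}$ which
generates the translations, obeys linear energy bounds, and satisfies a state-independent
quantum energy inequality. The logarithmic bound alone already forces the light ray algebras
to be non-trivial.
\end{abstract}

\section{Introduction and Overview}

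This paper concerns the problem of recovering the conserved currents of a quantum field theory
from its local observables. In Lagrangian field theory, translation invariance comes with an
energy-momentum tensor. In the algebraic framework, only the total energy and momentum are
given, and it is not clear that they have a density.

Doplicher \cite{Do} and Buchholz, Doplicher and Longo \cite{BDL86} showed that the split
property provides local implementers for symmetries. It has been conjectured since then that
Noether currents emerge when the localization regions shrink to a point, see \cite{BH}. This
was confirmed by Carpi for the energy-momentum tensor of certain chiral conformal models
\cite{Ca}, and by Morsella and Tomassini for the internal symmetries of free scalar fields
\cite{MT}. In these cases the current is known to exist beforehand. We know of no earlier
theorem that produces an energy-momentum tensor in a non-conformal theory from properties of
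its net. The difficulty is that a local implementer is fixed only up to local operators, which
are hard to control in the pointlike limit.

Here we obtain such a theorem for massive theories in two dimensions. It rests on two
properties. ``Property (L)'' is a weak form of the logarithmic law for entanglement
\cite{CC,CH}: the mutual information of two wedges at distance $s$ is $O(\log\frac1s)$ along
some sequence $s\to0$. Physically, it says that the ultraviolet central charge is finite. A
bound of this type is also assumed in the recent proofs of the entropic $c$-theorem by
Kudler-Flam \cite{KF} and Rashkov \cite{Ra}. ``Property (S)'' is strong additivity of the
algebras localized in intervals of a light ray. It does not presuppose that there are any
observables in such intervals. Under (L) and (S), we construct Wightman fields $T_{\mu\nu}$
affiliated with the net, such that
\[
 \partial^\mu T_{\mu\nu}=0,\qquad \int dx^1\,[T_{0\nu}(x),A]=[P_\nu,A]\qquad
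 \text{for local }A
\]
(Thm.~\ref{main}). On light rays they satisfy an inequality of the form found by Flanagan
\cite{Fl} and Fewster and Hollands \cite{FH} in conformal theories.

\bigskip

The construction has three steps. After fixing the framework in Section~\ref{sec2}, we consider
in Section~\ref{sec3} the modular group of the product state of two wedges. As the gap between
the wedges becomes lightlike, this group acts piecewise by M\"obius transformations. We compare
two such groups by the resolvent method of Petz \cite{Pe} and Carlen and Vershynina \cite{CV}.
Property (L) then yields non-zero weak limits, and we find that every piecewise M\"obius
$C^1$-diffeomorphism $\gamma$ of a light ray is implemented by a unitary $U_\gamma$.

The idea that chiral diffeomorphisms have a modular origin is due to Schroer and Wiesbrock
\cite{SW}, and Weiner used piecewise M\"obius maps in conformal nets \cite{We}. Kim, Li, Lin,
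McGreevy and Shi build Virasoro generators from modular Hamiltonians of lattice ground states
\cite{KLLMS}. In our setting the theory is massive, and the unitaries act on its wedge algebras.

The estimate obtained in this way is too weak to differentiate $U_\gamma\Om$. The second step,
in Section~\ref{sec4}, improves it. We show that $U_\gamma\Om$ has finite lightlike momentum,
and that this momentum depends locally on $\gamma$. Locality and scaling then determine it up to
one constant: it is $\kappa\int(g')^2$, where $g=(\gamma')^{-1/2}$.

In Section~\ref{sec5} we differentiate. Positivity of the transformed momentum gives the energy
bounds, and the tensor is assembled from the two light rays. We close with the questions that
remain open. In particular, we do not prove that $T_{\mu\nu}$ is symmetric.

\section{Massive theories and their light ray algebras}\label{sec2}

\subsection{Wedge algebras and mutual information}

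We use the coordinates $u=x^1+x^0$, $v=x^1-x^0$, so that the right wedge is
$W_R=\{u>0,v>0\}$. A \emph{massive theory} consists of the following data on a separable
Hilbert space $\Hil\neq\Cl\Om$.
\begin{enumerate}
\item Translations $U(u,v)=e^{i(uP-v\bar P)}$ with $P,\bar P\ge0$, which fix the unit vector
$\Om$ and have a mass gap: $P\bar P\geq {\rm const}>0$ on $\Om^\perp$. We put $H=P_0=P+\bar P$,
$P_1=P-\bar P$ and $\omega=\langle\Om,\cdot\,\Om\rangle$.
\item A von Neumann algebra $\M$ with $\M(x):=U(x)\M U(x)^*\subset\M$ for $x\in W_R$. The vector
$\Om$ is required to be cyclic for the algebra $\A(O)=\M(x)\cap\M(y)'$ of every double cone
$O=(x+W_R)\cap(y-W_R)$.
\end{enumerate}
By Borchers' theorem \cite{Bo}, the modular data $\Delta,J$ of $(\M,\Om)$ satisfy
\[
 \Delta^{it}U(u,v)\Delta^{-it}=U(e^{-2\pi t}u,e^{2\pi t}v),\qquad JU(x)J=U(-x).
\]
Thus $O\mapsto\A(O)$ is a local, Poincar\'e covariant net. Conversely, every massive
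Haag-Kastler net with the Bisognano-Wichmann and Reeh-Schlieder properties gives such data, with
$\A$ its dual net. Note that $P$ has no eigenvectors other than the multiples of $\Om$. The
spatially reflected theory, given by $\M'$ and $U(-v,-u)$, is again massive, with $P$ and
$\bar P$ exchanged.

The theory has the \emph{split property} if for $y-x=(u,v)\in W_R$, the algebra
$\N=\M(x)'\vee\M(y)$ is naturally isomorphic to the tensor product of its two constituents. Then
$\N$ carries the faithful normal product state $\omega_\otimes=\omega\otimes\omega$. The mutual
information is the relative entropy $S(\omega|_\N\|\omega_\otimes)$. By covariance and
monotonicity it is a decreasing function $I(\sigma)$ of $\sigma=uv$.

\begin{definition}
A massive theory has property (L) if it has the split property and
\[
 k:=\liminf_{\sigma\to0}\frac{I(\sigma)}{\log(1/\sigma)}<\infty .
\]
\end{definition}

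This property can be checked by means of the modular nuclearity condition \cite{BDL90,BL}. Let
$\nu(s)$ be the infimum of $\sum_j(\|\varphi_j\|\|\xi_j\|)^{1/2}$ over all
$\varphi_j\in\M^*$, $\xi_j\in\Hil$ with
\[
 \Delta^{1/4}U(s,s)A\Om=\sum_j\varphi_j(A)\,\xi_j,\qquad A\in\M .
\]

\begin{proposition}\label{nuc}
If $\nu(s)\le Cs^{-N}$ for some $C,N$ and all small $s>0$, then (L) holds.
\end{proposition}
\begin{proof}
The split property follows from \cite{BDL90,BL}. We bound $I$ by a domination argument as in
\cite{HS}. Passing to normal parts, we may take the $\varphi_j$ normal. For $l\in\M'$ and
$r=U(s,s)AU(s,s)^*$,
\[
 \omega(lr)=\sum_j\langle\Delta^{-1/4}l^*\Om,\xi_j\rangle\,\varphi_j(A),\qquad
 \|\Delta^{-1/4}l^*\Om\|\le\|l\| .
\]
Decomposing each functional into four positive ones, we get
$\omega\le\sum_j\lambda_j\,\mu_j\otimes\mu_j'$ with normal states $\mu_j,\mu_j'$ and
$\lambda_j\le4\|\varphi_j\|\|\xi_j\|$. Put $Z=\sum_j\lambda_j^{1/2}$ and
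$\mu=Z^{-1}\sum_j\lambda_j^{1/2}\mu_j$, and define $\mu'$ in the same way. Then
$\omega\le Z^2\mu\otimes\mu'$. Among product states, $\omega_\otimes$ minimizes the relative
entropy of $\omega$ \cite{OP}. Hence
$I(s^2)\le S(\omega\|\mu\otimes\mu')\le2\log Z$, and so $I(s^2)\le2\log(2\nu(s))$.
\end{proof}

\subsection{Light ray algebras}\label{ray}

For $a<b$ we put
\[
 \M_a:=\M(a,0),\qquad \A(a,b):=\M_a\cap\M_b' .
\]
These algebras can be trivial for general half-sided translations \cite{LTU,LS}.

The closure $\Hil_0$ of $\A(a,b)\Om$ does not depend on the interval, cf.~\cite{BLM}. Indeed, a
vector orthogonal to it is orthogonal to $\A(a',b')\Om$ for all shorter intervals, because
$P\ge0$. It is then so for all intervals, by the analyticity of $t\mapsto\Delta^{it}A\Om$,
$A\in\M$. The algebra generated by the $\A(a,b)$ with $a>0$ is invariant under the modular group
of $\M$, so its own modular group on $\Hil_0$ consists of the dilations. By
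\cite[Thm.~1.4]{GLW}, a translation-dilation covariant local net on $\Rl$ with these two
properties extends to a M\"obius covariant net on the circle.

Since $\Om$ separates $\A(a,b)$, restriction to $\Hil_0$ is faithful on this algebra. We
therefore have the following facts on $\Hil$.
\begin{itemize}
\item A M\"obius map $m$ without pole in $[a,b]$ induces an $\omega$-preserving isomorphism
$\alpha_m:\A(a,b)\to\A(ma,mb)$, continuous in $m$. For affine $m$ it is given by the Poincar\'e
group, and $J\alpha_m(A)J=\alpha_{\check m}(JAJ)$ with $\check m(x)=-m(-x)$.
\item $\A(a,b)$ is a factor, generated by the algebras of relatively compact subintervals. Its
modular group is given by the M\"obius maps fixing $a,b$ with derivative $e^{-2\pi t}$ at $a$.
\end{itemize}

\begin{definition}
A massive theory has property (S) if $\A(a,c)=\A(a,b)\vee\A(b,c)$ for all $a<b<c$, and the same
holds in the reflected theory.
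\end{definition}

Property (S) holds if the light ray nets are trivial, and also if they are, for example, nets of
$U(1)$ currents or completely rational nets. As $\A(x_0,x_n)$ is a factor, it implies
\begin{equation}\label{irr}
 \M_{x_0}'\vee\A(x_0,x_1)\vee\dots\vee\A(x_{n-1},x_n)\vee\M_{x_n}=\B(\Hil),
 \qquad x_0<\dots<x_n .
\end{equation}
We call the algebras on the left the \emph{pieces} belonging to the \emph{knots}
$x_0,\dots,x_n$. From now on we assume (L) and (S).

\section{Piecewise M\"obius transformations from modular theory}\label{sec3}

\subsection{Implementers}

The \emph{profile} of an increasing $C^1$-diffeomorphism $\gamma$ of $\Rl$ is
$g_\gamma=(\gamma')^{-1/2}$. We have $g_{\gamma\eta}=(g_\gamma\circ\eta)\,g_\eta$, and $\gamma$
is a M\"obius map on an interval if and only if $g_\gamma$ is affine there. Let $\G$ be the
group of all $\gamma$ whose profile is piecewise affine, with finitely many corners and the same
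constant value near $+\infty$ and $-\infty$. We write $\tau_s(x)=x+s$.

Take the corners of $g_\gamma$ as knots. On each piece, $\gamma$ induces an isomorphism
$\beta_\gamma$. On the bounded pieces it is $\alpha_m$. On each of the two wedge algebras it is
the Poincar\'e transformation $(u,v)\mapsto(\lambda u+b,v/\lambda)$, where
$\gamma(u)=\lambda u+b$ on the corresponding half-line. A unitary $U_\gamma$ \emph{implements}
$\gamma$ if ${\rm Ad}\,U_\gamma=\beta_\gamma$ on all pieces. By \eqref{irr}, it is unique up to a
phase. By (S), additional knots between the outermost ones make no difference. Affine maps are
implemented by the Poincar\'e group. We put
\[
 d(\gamma):=\big(1-|\langle\Om,U_\gamma\Om\rangle|^2\big)^{1/2},
\]
and $d(\gamma):=1$ if $\gamma$ has no implementer.

\begin{lemma}\label{lim}
Let $w_n$ be unitaries with $w_nzw_n^*\to\beta_\gamma(z)$ strongly, for all $z$ in a generating
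self-adjoint subset of each piece. Then
$d(\gamma)^2\le\liminf_n(1-|\langle\Om,w_n\Om\rangle|^2)$.
\end{lemma}
\begin{proof}
Any weak limit point $W$ satisfies $Wz=\beta_\gamma(z)W$. By \eqref{irr}, $W^*W$ and $WW^*$ are
scalars. Thus $W=0$, or $W=\lambda U_\gamma$ with $|\lambda|\le1$.
\end{proof}

A \emph{hat} is an element of $\G$ with knots $x_0<x_1<x_2$ at which its profile has the values
$1,y,1$. We call $y$ its height and $r=(x_1-x_0)/(x_2-x_0)$ its shape. Its value of $d$ depends
only on these two numbers and is denoted $D(r,y)$. By Lemma~\ref{lim}, $D$ is lower
semicontinuous. A hat multiplies both lengths $x_j-x_{j-1}$ by $1/y$. Hence hats of equal shape,
placed on matching knots, compose by multiplication of their heights.

\subsection{Two lemmas on modular operators}

Let $\N_2\subset\N_1$ be von Neumann algebras for which $\Om$ is cyclic and separating, and let
$\varphi$ be a faithful normal state on $\N_1$. The relative modular operator $\Delta_j$ is
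defined by the closure of the form $\|\Delta_j^{1/2}z\Om\|^2=\varphi(zz^*)$, $z\in\N_j$. The
relative entropy on $\N_j$ is $S_j=-\langle\Om,\log\Delta_j\,\Om\rangle$. Recall that
$\Delta_j^{it}$ acts on $\N_j$ as the modular group $\sigma_t$ of $\varphi$, and on $\N_j'$ as
the modular group $\sigma_{-t}$ of $\omega$.

\begin{lemma}\label{stab}
If $S_1<\infty$, then
\[
 \frac\pi2\int_\Rl\frac{\|(\Delta_1^{it}-\Delta_2^{it})\Om\|^2}{\sinh^2\pi t}\,dt\le S_1-S_2 .
\]
\end{lemma}
\begin{proof}
We follow \cite{Pe,CV}. Put $R_j=(\Delta_j+\lambda)^{-1}$, $\lambda>0$. The form of $\Delta_2$ is
a restriction of that of $\Delta_1$. Hence $R_2\Om$ is the orthogonal projection of $R_1\Om$ onto
$\dom\Delta_2^{1/2}$ with respect to the form $q$ of $\Delta_1+\lambda$, and
\[
 \langle\Om,(R_1-R_2)\Om\rangle=q\big((R_1-R_2)\Om\big)\ge\lambda\|(R_1-R_2)\Om\|^2 .
\]
The integral of the left side over $\lambda$ is $S_1-S_2$. So $G(y)=\lambda(R_1-R_2)\Om$, with
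$\lambda=e^y$, satisfies $\int\|G\|^2dy\le S_1-S_2$. By the spectral theorem,
\[
 \int e^{ity}G'(y)\,dy=\frac{\pi t}{\sinh\pi t}\,(\Delta_1^{it}-\Delta_2^{it})\Om .
\]
Plancherel's theorem gives the claim.
\end{proof}

The second lemma is a known continuity property, which we need without cyclicity in the limit.

\begin{lemma}\label{decr}
Let $\B_n$ be a decreasing sequence of von Neumann algebras with $\Om$ cyclic and separating, and
let $\B=\bigcap_n\B_n$. Then $\sigma_t^{\B_n}(z)\to\sigma^\B_t(z)$ strongly for $z\in\B$.
\end{lemma}
\begin{proof}
For any von Neumann algebra separated by $\Om$, the closure of the vectors $z\Om$, $z=z^*$, is
the symplectic complement of the corresponding space of the commutant. Since $\B_n'$ increases to
$\B'$, the real subspaces $K_n$ of the $\B_n$ decrease to the real subspace $K$ of $\B$. Let $R_n$
be the sum of the real projections onto $K_n$ and $iK_n$, and define $R$ from $K$ in the same way.
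Then $R_n\to R$ strongly. By \cite{RvD}, the modular operators are $(2-R_n)R_n^{-1}$ and, on
$\overline{\B\Om}$, $(2-R)R^{-1}$. On this subspace $R$ has neither $0$ nor $2$ as an eigenvalue.
Thus $\sigma_t^{\B_n}(z)\Om\to\sigma_t^\B(z)\Om$, which suffices as $\Om$ separates $\B_1$.
\end{proof}

\subsection{Existence of the implementers}

\begin{proposition}\label{impl}
Every $\gamma\in\G$ is implemented, and
\begin{equation}\label{dini}
 \int_1^\infty\frac{D(1/y,y)^2}{(y-1)^2}\,dy\le k .
\end{equation}
\end{proposition}
\begin{proof}
Fix $0<\rho<1$. There is a sequence $\eps\downarrow0$ along which
\[
 \lim\big(I(\rho\eps)-I(\eps)\big)\le k\log(1/\rho).
\]
Otherwise, summing over $\eps=\rho^n\eps_0$ and using the monotonicity of $I$ would contradict
the definition of $k$. We apply Lemma~\ref{stab} to $\varphi=\omega_\otimes$ and
\[
 \N_1=\M(0,-\eps)'\vee\M_\rho,\qquad \N_2=\M(0,-\eps)'\vee\M_1 ,
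\]
so that $S_1-S_2=I(\rho\eps)-I(\eps)$.

Fix $t$ and put $\lambda=e^{-2\pi t}$. For $b>0$, let $\phi_b$ be the map given by $x/\lambda$
for $x\le0$, by $b+\lambda(x-b)$ for $x\ge b$, and on $[0,b]$ by the M\"obius map fixing the
endpoints with derivative $1/\lambda$ at $0$. Its profile is continuous, with the values
$\lambda^{1/2}$ at $0$ and $\lambda^{-1/2}$ at $b$. Therefore $\gamma=\phi_1^{-1}\phi_\rho$ is a
hat with
\[
 \text{knots }0,\rho,y,\qquad\text{height }y:=\rho+(1-\rho)/\lambda .
\]
We claim that $w_\eps=\Delta_2^{-it}\Delta_1^{it}$ satisfies the hypothesis of Lemma~\ref{lim}
for this $\gamma$. We check the four pieces.
\begin{itemize}
\item On $\M(0,-\eps)'$ both modular groups agree, so $w_\eps$ acts trivially. These algebras
increase to $\M_0'$.
\item On $\M_y$, $w_\eps$ acts as a boost about $(\rho,0)$ followed by the inverse boost about
$(1,0)$. This is the translation $\beta_\gamma$.
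\item On $\A(\rho,y)\subset\M_\rho$, $\Delta_1^{it}$ acts as $\phi_\rho$, with image
$\A(\rho,1)$. The algebras $\N_2'$ decrease to $\A(0,1)$. By Lemma~\ref{decr}, the action of
$\Delta_2^{-it}$ on $\A(0,1)$ converges to that of $\phi_1^{-1}$.
\item On $\A(0,\rho)$, the action of $\Delta_1^{it}$ converges to that of $\phi_\rho$ by the same
lemma. The images stay in $\N_1'\subset\N_2'$, on which $\Delta_2^{-it}$ preserves $\omega$. So
the two limits can be composed.
\end{itemize}

Now $\|(\Delta_1^{it}-\Delta_2^{it})\Om\|^2\ge1-|\langle\Om,w_\eps\Om\rangle|^2$, and
$\frac\pi2\sinh^{-2}(\pi t)\,dt=(1-\rho)(y-1)^{-2}dy$. Lemmas~\ref{lim} and \ref{stab} and Fatou's
lemma give
\begin{equation}\label{rho}
 \int_\rho^\infty\frac{D(\rho/y,y)^2}{(y-1)^2}\,dy\le k\,\frac{\log(1/\rho)}{1-\rho}.
\end{equation}
Letting $\rho\to1$ and using lower semicontinuity, we obtain \eqref{dini}.

Next, integrate \eqref{rho} over $\rho$ and substitute $r=\rho/y$. For almost every $r$, the
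function $D(r,y)^2(y-1)^{-2}$ is then integrable near $y=1$. For such $r$, we have $D(r,y)<1$ on
a set of heights of positive measure. The implemented heights form a subgroup of $\Rl_+$, so all
hats of shape $r$ are implemented.

Consider an arbitrary hat $\gamma$, with knots $0,r,1$. For $c\in(r,1)$, let $\gamma_1$ be the hat
whose profile interpolates $g_\gamma$ at $0,c,1$. Then $\gamma\gamma_1^{-1}$ is a hat with knots
$\gamma_1(0),\gamma_1(r),\gamma_1(c)$. Its shape is a non-constant real analytic function of $c$.
For almost every $c$ both factors are implemented, and hence so is $\gamma$.

Finally, for $\gamma\in\G$, let $g_{\gamma_1}$ arise from $g_\gamma$ by omitting an inner knot
and interpolating. Then $\gamma\gamma_1^{-1}$ is a hat, up to a translation, and no new knots
occur. Induction on the number of knots finishes the proof.
\end{proof}

By \eqref{irr}, $\gamma\mapsto U_\gamma$ is a projective representation of $\G$. If $\gamma$ is
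the identity outside $(a,b)$, then $U_\gamma\in\A(a,b)$. If it is the identity on $(a,b)$, then
$U_\gamma$ commutes with $\A(a,b)$. The map $x\mapsto-\gamma(-x)$ is implemented by $JU_\gamma J$.
Moreover, $d(\gamma)$ is half the trace distance of the vector states of $U_\gamma\Om$ and $\Om$.
Hence
\[
 d(\gamma\eta)\le d(\gamma)+d(\eta),\qquad d(\gamma^{-1})=d(\gamma),
\]
and $d$ is unchanged by composition with affine maps on either side.

\section{The momentum of the transformed vacuum}\label{sec4}

For $\gamma\in\G$ with profile $g$, we consider
\[
 E(g):=\|P^{1/2}U_\gamma\Om\|^2\in[0,\infty].
\]
By covariance, $E$ is invariant under translations and reflections of $g$, and
\begin{equation}\label{scale}
 E(\lambda g)=\lambda^2E(g),\qquad E\big(g(\cdot/\lambda)\big)=E(g)/\lambda .
\end{equation}

\subsection{Finiteness}

A function $f(s)$, defined for small $s$ of one sign, will be called \emph{admissible} if
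$|f(s)|^2/s^2$ is integrable at $0$. A path $\gamma_s$ in $\G$ is admissible if $d(\gamma_s)$ is.
Products and inverses of admissible paths are admissible, and for one-parameter groups the sign
of $s$ is irrelevant.

For a unit vector $\chi$ with spectral measure $\mu$ for $P$, we have
\begin{align*}
 \int_0^\infty\|(e^{isP}-1)\chi\|^2\,\frac{ds}{s^2}&=\pi\int p\,d\mu(p),\\
 \int_0^\infty\big(1-|\langle\chi,e^{isP}\chi\rangle|^2\big)\frac{ds}{s^2}
 &=\frac\pi2\iint|p-q|\,d\mu(p)\,d\mu(q).
\end{align*}
Thus $\chi\in\dom P^{1/2}$ if and only if $\|(e^{isP}-1)\chi\|$ is admissible. In that case,
\begin{equation}\label{exp}
 \|(e^{isP}-1)\chi\|=o(|s|^{1/2}),\qquad
 \langle\chi,e^{isP}\chi\rangle=1+is\|P^{1/2}\chi\|^2+o(s).
\end{equation}
The second identity shows that $E(g_\gamma)<\infty$ if and only if $\gamma^{-1}\tau_s\gamma$ is
admissible.

A \emph{bump} is a profile which is constant, rises affinely to a higher level, stays there on an
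interval of positive length, and falls affinely to its original value.

\begin{lemma}\label{bump}
$E(g)<\infty$ for every bump $g$.
\end{lemma}
\begin{proof}
Let $q\ge0$ be continuous, piecewise affine, and constant near $\pm\infty$, and let
$\phi^q_s\in\G$ be the flow of the vector field $q^2$. For the ramp $q(x)=\min(1,\max(x,0))$ and
$s>0$, the map $\phi^q_{-s}$ is a hat of shape $1/(1+s)$ and height $1+s$. So this flow is
admissible by \eqref{dini}. By affine covariance and reflection, the same holds for all rising
and falling ramps with base level $0$. Let $q$ be a trapezoid with base level $0$ and a flat top
of height $y$ and positive length. Then $q$ is the minimum of a rising ramp $q_+$ and a falling
ramp $q_-$, and $\phi^q_s=\phi_s^{q_-}\tau_{-y^2s}\phi_s^{q_+}$ for small $s$. Hence $\phi^q_s$ is
admissible too.

By \eqref{scale} we may assume that $g=1$ precisely outside $(a,b)$. Let $\gamma$ be the identity
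to the left of $a$ and $\tau_\delta$ to the right of $b$. Choose the trapezoid $q$ with height
$1$, top $[a,b+\delta]$, and the same slopes as $g$. The conjugated flow
$\gamma^{-1}\phi_s^q\gamma$ belongs to $(q\circ\gamma)\,g$. This function is the trapezoid
obtained by continuing the sides of $g$ down to $0$. So $\gamma^{-1}\phi^q_s\gamma$ is
admissible.

We now remove the two sides of $q$ in turn. For $s>0$, the admissible path
$\zeta_s=\phi^{q_-}_{-s}\phi_s^q$ is the identity on $[a,\infty)$, and therefore commutes with
$\gamma$. Consequently
\[
 \gamma^{-1}\phi_s^{q_-}\gamma=(\gamma^{-1}\phi_s^q\gamma)\,\zeta_s^{-1}
\]
is admissible for $s>0$, and then also for $s<0$. For $s<0$, the admissible path
$\zeta_s'=\tau_{-s}\phi_s^{q_-}$ is the identity on $(-\infty,b+\delta]$. So
$\gamma^{-1}\zeta'_s\gamma=\tau_{-\delta}\zeta_s'\tau_\delta$ is admissible. It follows that
$\gamma^{-1}\tau_s\gamma=(\gamma^{-1}\phi_s^{q_-}\gamma)(\gamma^{-1}\zeta_s'\gamma)^{-1}$ is
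admissible.
\end{proof}

\subsection{Locality and the exact formula}

\begin{lemma}\label{loc}
Let $Y$ be a closed half-line or a bounded open interval. Let $g_1,g_2,\tilde g_1,\tilde g_2$ be
profiles such that $g_1=g_2$ and $\tilde g_1=\tilde g_2$ on $Y$, and $\tilde g_j=g_j$ outside a
compact subset of $Y$. If $E(g_1),E(g_2),E(\tilde g_1)$ are finite, then so is $E(\tilde g_2)$,
and
\[
 E(\tilde g_2)-E(g_2)=E(\tilde g_1)-E(g_1).
\]
\end{lemma}
\begin{proof}
Choose $\gamma_1,\gamma_2$ with profiles $g_1,g_2$ which agree on $Y$. Then $\tilde g_j$ is the
profile of $\eta\gamma_j$, with the same $\eta$ for $j=1,2$. Put $\psi_j=U_{\gamma_j}\Om$ and
\[
 v_s=U_\eta^*e^{isP}U_\eta e^{-isP}.
\]
This unitary implements $\eta^{-1}\tau_s\eta\tau_{-s}$. For small $s$, this map is the identity
outside a bounded subinterval of $\gamma_1(Y)$, provided we take $s>0$ if $Y=[a,\infty)$ and
$s<0$ if $Y=(-\infty,a]$. On $\gamma_1(Y)$, the map $\gamma_2\gamma_1^{-1}$ is the identity. Its
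implementer therefore commutes with $v_s$, and
\[
 \langle\psi_j,v_s\psi_j\rangle\quad\text{and}\quad\|(v_s^*-1)\psi_j\|
 \quad\text{do not depend on }j .
\]
We also have $\|(e^{isP}-1)U_\eta\psi_j\|=\|(e^{isP}-1)\psi_j-(v_s^*-1)\psi_j\|$. For $j=1$, this
shows that $\|(v_s^*-1)\psi_j\|$ is admissible and $o(|s|^{1/2})$. For $j=2$, it then shows that
$E(\tilde g_2)<\infty$. Finally,
\[
 \langle U_\eta\psi_j,e^{isP}U_\eta\psi_j\rangle=\langle v_s^*\psi_j,e^{isP}\psi_j\rangle
 =\langle\psi_j,v_s\psi_j\rangle+\langle\psi_j,e^{isP}\psi_j\rangle-1+o(s).
\]
The claim follows from \eqref{exp}.
\end{proof}

\begin{proposition}\label{energy}
There is a constant $0\le\kappa<\infty$ such that $E(g)=\kappa\int(g')^2$ for all profiles $g$.
\end{proposition}
\begin{proof}
\emph{Bumps.} Consider bumps from level $1$ to level $y$, whose sides have horizontal lengths
$\ell_1,\ell_2$ and whose top has length $m$. Apply Lemma~\ref{loc} to half-lines starting on the
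top. It shows that $E$ is a sum of a function of $\ell_1$, a function of $\ell_2$ and a function
of $m$. It also shows that lengthening the top by $m'$ changes $E$ by an amount $c(m')$ which
depends only on $m'$ and $y$. Then $c(2m')=2c(m')$, while \eqref{scale} gives $c(2m')=c(m')/2$.
So $c=0$. By reflection symmetry and \eqref{scale},
\[
 E=A(y)\,(\ell_1^{-1}+\ell_2^{-1})
\]
for some $A(y)\ge0$.

\emph{Staircases.} Suppose that $g$ is built from a constant by repeatedly placing a bump in the
interior of a flat stretch. By Lemma~\ref{loc}, with $g_1$ constant, each step adds the momentum
of that bump. Hence
\begin{equation}\label{sum}
 E(g)=\sum z^2A(z'/z)/\ell .
\end{equation}
The sum runs over the slanted segments, with $z<z'$ their levels and $\ell$ their horizontal
length.

\emph{Removing flat stretches.} Let $g\ge g(\infty)$. Subdivide its graph at finitely many
levels, including those of all corners, and insert a flat stretch of length $m_i\ge0$ at the
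$i$-th subdivision point. If all $m_i>0$, the result is a staircase and \eqref{sum} holds. We
claim that \eqref{sum} still holds if some of the $m_i$ vanish, and argue by induction on their
number. To pass to $m_i=0$, let $g_1$ have $m_i=2$, and let $g_2$ have $m_i=1$. Translate them so
that $0$ is the midpoint of this stretch in $g_1$ and its left endpoint in $g_2$. They then agree
on $Y=[0,\infty)$. Deleting the stretch $[0,1]$ produces $\tilde g_1$ with $m_i=1$ and
$\tilde g_2$ with $m_i=0$. Lemma~\ref{loc} gives the induction step. So \eqref{sum} holds for $g$
itself, with any such subdivision.

\emph{The function $A$.} Take a bump from level $1$ to level $y_1y_2$ with slopes $\pm1$, where
$y_1,y_2>1$. Evaluate \eqref{sum} with and without the additional level $y_1$. For
$F(y)=A(y)/(y-1)$, this gives
\[
 F(y_1y_2)=F(y_1)+y_1F(y_2).
\]
The left side is symmetric in $y_1,y_2$. Hence $F(y)=\kappa(y-1)$ with a constant $\kappa$, and
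\eqref{sum} becomes $\kappa\int(g')^2$.

\emph{General profiles.} Let $g_1$ be a bump with base level below $\min g$, whose top has level
$g(\infty)$ and contains all corners of $g$ in its interior. Let $\tilde g_1$ be obtained by
replacing this top by $g$. Apply Lemma~\ref{loc} with $g_2=g(\infty)$ and $\tilde g_2=g$. The
formula is known for $g_1$ and $\tilde g_1$, and so it follows for $g$.
\end{proof}

Small momentum does not in general imply closeness to the vacuum, as $P$ has no gap. For our
vectors it does, by locality.

\begin{lemma}\label{dist}
Let $\gamma\in\G$ be the identity on $(-\infty,a]$ and a translation on $[b,\infty)$. Put $R=b-a$
and $R'=\gamma(b)-a$. Then $d(\gamma)^2\le(R+R')\,\kappa\int(g_\gamma')^2$.
\end{lemma}
\begin{proof}
We have $U_\gamma\in\M_a$, and $V=U_\gamma e^{i(R-R')P}$ commutes with $\M_{a+R'}$. Let $U_0,V_0$
be these operators minus their common vacuum expectation value, so that $U_0\Om=V_0\Om$. Let
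$\mu,\tilde\mu$ be the spectral measures of $P$ in $U_0\Om$ and $U_0^*\Om$. Both have mass
$d^2=d(\gamma)^2$ and no atom at $0$. For $x\ge0$, the translate of $U_0$ by $x+R'$ commutes with
$V_0^*$. Taking vacuum expectation values,
\[
 \int e^{i(x+R')p}\,d\mu(p)=\int e^{-i(x+R)p}\,d\tilde\mu(p).
\]
Multiply by $e^{-\eps x}$, integrate over $x>0$, and take imaginary parts. Since
\[
 {\rm Im}\,\frac{e^{iR'p}}{\eps-ip}\ge\frac p{p^2+\eps^2}-R',\qquad
 {\rm Im}\,\frac{e^{-iRp}}{\eps+ip}\le R ,
\]
the limit $\eps\to0$ gives $\int p^{-1}d\mu\le(R+R')d^2$. By the Cauchy-Schwarz inequality,
$d^4\le(R+R')\,d^2E(g_\gamma)$.
\end{proof}

\section{The energy-momentum tensor}\label{sec5}

\subsection{Infinitesimal transformations of the vacuum}

By a \emph{spline} we mean a real, piecewise quadratic $C^1$-function $f$ with finitely many
knots, which vanishes near $-\infty$ and is constant near $+\infty$. For a finite set $X$ of
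knots, let $\N(X)$ be the $*$-algebra generated by the smooth elements of the pieces. Here an
element of a bounded piece is called smooth if it is localized in a relatively compact
subinterval and is norm-smooth under the $\alpha_m$. An element of a wedge algebra is smooth if
it is norm-smooth under all translations. By \eqref{irr}, $\N(X)$ is weakly dense in $\B(\Hil)$.

If $X$ contains the knots of $f$, then $f$ is a M\"obius vector field on each piece. Let
$\gamma_t\in\G$ be the identity near $-\infty$, with profile $1-tf'/2$. Then
$\partial_t\gamma_t|_{t=0}=f$, and
\[
 \delta_f(z):=\partial_t\,U_{\gamma_t}zU_{\gamma_t}^*\big|_{t=0},\qquad z\in\N(X),
\]
exists in norm. It is a derivation, given on each piece by the infinitesimal M\"obius action. In
particular it is linear in $f$.

\begin{lemma}\label{theta}
For each spline $f$ there is a unique vector $\theta(f)\perp\Om$ with
\begin{equation}\label{ward}
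 \omega(\delta_fz)=i\langle\theta(f),z\Om\rangle-i\langle z^*\Om,\theta(f)\rangle,
 \qquad z\in\N(X).
\end{equation}
It is linear in $f$, independent of $X$, and satisfies
$U_m\theta(f)=\theta(m'\cdot f\circ m^{-1})$ for affine $m$, where $U_m\Om=\Om$. With a constant
$C$ independent of $f$,
\begin{equation}\label{norm}
 \|\theta(f)\|^2\le C\|f'\|_2\|f''\|_2,\qquad\|(1+P)^{-1}\theta(f)\|\le C\|f'\|_2 .
\end{equation}
\end{lemma}
\begin{proof}
Choose phases with $\langle\Om,U_{\gamma_t}\Om\rangle\ge0$. By Lemma~\ref{dist}, the vectors
$i(U_{\gamma_t}^*-1)\Om/t$ stay bounded as $t\to0$. Any weak limit point is orthogonal to $\Om$
and satisfies \eqref{ward}. If the right side of \eqref{ward} vanishes on $\N(X)$ for some
$\theta\perp\Om$, it vanishes on $\B(\Hil)$, and so $\theta=0$. This proves uniqueness.
Linearity, covariance and independence of $X$ follow from it.

The distribution $f'''$ is a finite sum of point masses. Put $F(p)=\int e^{ipx}f'''(x)\,dx$. For
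two splines we have $f_1'''*f_2=f_2'''*f_1$, and translation covariance gives
$F_1(P)\theta(f_2)=F_2(P)\theta(f_1)$. For $f\neq0$, the function $F$ has only isolated zeros,
and $P$ has no eigenvalues on $\Om^\perp$. So the spectral measure of $P$ in $\theta(f)$ is
$|F|^2d\mu$, with a measure $\mu$ on $(0,\infty)$ independent of $f$. Replacing $f$ by
$\lambda f(\cdot/\lambda)$ replaces $F(p)$ by $\lambda^{-1}F(\lambda p)$. Dilation covariance
therefore forces $d\mu={\rm const}\cdot p^{-3}dp$. The spectral measure is thus a fixed multiple
of $p\,|\widehat{f'}(p)|^2dp$, which implies \eqref{norm}.
\end{proof}

By \eqref{norm}, $\theta(h)$ extends by continuity to all real $h$ with $h(-\infty)=0$ and
compactly supported $h'\in L^2$. It is a continuous functional on $\dom P$, and a vector if
$h'\in C_c^\infty$.

\subsection{Energy bounds}

The next proposition identifies $U_\gamma^*PU_\gamma$. We write $\mathcal L_a$ for the smooth
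elements of $\M_a'$.

\begin{proposition}\label{ident}
Let $\gamma\in\G$ be the identity on a neighbourhood of $(-\infty,a]$, with profile $g$. Then for
$l\in\mathcal L_a$,
\begin{equation}\label{id}
 \|P^{1/2}U_\gamma l\Om\|^2=\|P^{1/2}l\Om\|^2+\langle\theta(g^2-1),l^*l\Om\rangle
 +\kappa\|l\Om\|^2\int(g')^2 .
\end{equation}
\end{proposition}
\begin{proof}
The vector $U_\gamma l\Om=lU_\gamma\Om$ lies in $\dom P^{1/2}$, because $l$ is smooth. For small
$s>0$, the unitary $v_s=U_\gamma^*e^{isP}U_\gamma e^{-isP}$ commutes with $\M_a'$. By
\eqref{exp}, $\omega(v_s)=1+isE(g)+o(s)$, and so $\|(v_s^*-1)l\Om\|=O(s^{1/2})$. Put
$\varphi=(l^*l-\|l\Om\|^2)\Om\in\dom P$. Then
\[
 \langle U_\gamma l\Om,e^{isP}U_\gamma l\Om\rangle
 =\langle l\Om,e^{isP}l\Om\rangle+isE(g)\|l\Om\|^2+\langle v_s^*\Om,\varphi\rangle+o(s).
\]
It thus suffices to show
\begin{equation}\label{goal}
 \langle v_s^*\Om,\varphi\rangle=is\,\langle\theta(g^2-1),\varphi\rangle+o(s).
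\end{equation}

The unitary $v_s$ implements $\eta=\gamma^{-1}\tau_s\gamma\tau_{-s}$. We have
$\eta(x)=x+s(g(x)^2-1)+O(s^2)$, and its profile is $G(x)=g(x-s)/g(\eta(x))$. Thus $G-1=O(s)$
uniformly, with support in a fixed interval, and $(G-1)/s\to-gg'$ almost everywhere. The
derivative $G'$ is $O(1)$ within distance $O(s)$ of the corners of $g$, and $O(s)$ elsewhere. So
$\|G'\|_2^2=O(s)$.

For $0\le t\le1$, let $\eta_t$ be the identity near $-\infty$, with profile $G_t=1+t(G-1)$. The
vector fields $f_t=\partial_t\eta_t\circ\eta_t^{-1}$ are splines, with
\[
 f_t'\circ\eta_t=-2(G-1)/G_t,\qquad f_t''\circ\eta_t=-2G' .
\]
Put $\theta_t=\theta(f_t)$. By \eqref{norm}, $\|\theta_t\|=O(s^{3/4})$. Moreover,
$f_t'/s\to(g^2)'$ in $L^2$, and so
$\langle\theta_t,\varphi\rangle=s\langle\theta(g^2-1),\varphi\rangle+o(s)$. Let
$V_t=U_{\eta_t}$, with $\omega(V_t)\ge0$, and put $\chi_t=V_t^*\Om$. Lemma~\ref{dist} gives
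$\|(V_t-1)\Om\|=O(s^{1/2})$. Since $V_t$ commutes with $l^*l$, also
$\|(V_t-1)\varphi\|=O(s^{1/2})$. All these estimates are uniform in $t$.

Let $X$ be the set of corners of $G$. For $z\in\N(X)$, the derivative of $V_tzV_t^*$ is
$\delta_{f_t}(V_tzV_t^*)$. By \eqref{ward},
\[
 \langle\chi_1,z\chi_1\rangle-\omega(z)=i\int_0^1\big(\langle V_t^*\theta_t,z\chi_t\rangle
 -\langle\chi_t,zV_t^*\theta_t\rangle\big)\,dt .
\]
By Kaplansky's theorem and dominated convergence, this extends to all $z\in\B(\Hil)$. We insert
$z=|\varphi\rangle\langle\Om|$ and use $\varphi\perp\Om$. This gives
\[
 \langle\chi_1,\varphi\rangle\langle\Om,\chi_1\rangle
 =i\int_0^1\langle\theta_t,\varphi\rangle\,dt+O(s^{5/4}).
\]
Both $\langle\Om,\chi_1\rangle$ and the phase relating $V_1$ to $v_s$ are $1+O(s)$. This proves
\eqref{goal}.
\end{proof}

\begin{proposition}\label{T}
Let $h$ be real, with $h(-\infty)=0$ and $h'\in C_c^\infty(a,b)$. There is a symmetric form
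$T(h)$ on $\dom P^{1/2}$, linear in $h$ and covariant under affine maps in the same way as
$\theta(h)$, such that:
\begin{enumerate}
\item $\pm T(h)\le C(\|h'\|_1+\|h'\|_2)(1+P)$, with $C$ independent of $h$.
\item $T(h)$ commutes with the smooth elements of $\M_a'$, and $T(h)-h(\infty)P$ commutes with
those of $\M_b$.
\item $T(g^2)\ge-\kappa\int(g')^2$ for all real $g\in C_c^\infty(\Rl)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Approximate $h$ by splines in \eqref{ward}. For smooth $l\in\M_a'$ and $r\in\M_b$, we get
\begin{equation}\label{lr}
 \langle\theta(h),lr\Om\rangle=\langle\Om,lr\,\theta(h)\rangle+h(\infty)\,\omega(l[P,r]).
\end{equation}
Define $T(h)l\Om:=l\theta(h)$ on $\mathcal L_a\Om$. This operator is symmetric by \eqref{lr} with
$r=1$. Its domain is dense, contained in $\dom P$, and invariant under $e^{isP}$ for $s\le0$. It
is therefore a core for $P$.

Suppose that $h>-1$. Choose profiles $g_n$ with corners to the right of $a$, such that
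$g_n'\to(\sqrt{1+h})'$ and $(g_n^2)'\to h'$ in $L^2$. To do so, interpolate $\sqrt{1+h}$ finely on
$(a,b)$, and return to the value $1$ along an affine segment of length $n$. The left side of
\eqref{id} is non-negative. In the limit we obtain, on $\mathcal L_a\Om$,
\begin{equation}\label{lower}
 P+T(h)+\kappa\int\big((\sqrt{1+h})'\big)^2\ge0 .
\end{equation}
For general $h$, apply this to $\pm h/(2N)$ with $N=\|h'\|_1+\|h'\|_2$. This gives i). So $T(h)$
extends uniquely to $\dom P^{1/2}$, and the extension does not depend on $a$. Linearity and
covariance are inherited from $\theta$. For iii), put $h=\lambda^2g^2$ in \eqref{lower}, bound
the integral by $\lambda^2\int(g')^2$, divide by $\lambda^2$, and let $\lambda\to\infty$.

The first statement of ii) holds on $\mathcal L_a\Om$ by definition. It extends by continuity,
since smooth operators are bounded on $\dom P^{1/2}$. By \eqref{lr}, the form $T(h)-h(\infty)P$
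maps $r\Om$ to $r\theta(h)$ for smooth $r\in\M_b$. These vectors also form a core for $P$, and
the second statement follows in the same way.
\end{proof}

\subsection{The main theorem}

Let $\mathcal D=\bigcap_n\dom H^n$.

\begin{theorem}\label{main}
Consider a massive theory with properties (L) and (S). Then there are hermitian operator-valued
tempered distributions $T_{\mu\nu}$, with invariant domain $\mathcal D$, such that:
\begin{enumerate}
\item $T_{\mu\nu}$ transforms as a tensor field under the Poincar\'e group, and
$\partial^\mu T_{\mu\nu}=0$.
\item For real $f$, $\pm T_{\mu\nu}(f)\le\|f\|(1+H)$ with a Schwartz norm $\|f\|$, and
$T_{\mu\nu}(f)$ is essentially self-adjoint. If ${\rm supp}\,f$ lies in a double cone $O$, its
closure is affiliated with $\A(O)$. In particular, the $T_{\mu\nu}$ are local Wightman fields.
\item Let $A\in\A(O)$ be smooth under translations. Let $f(x)=\alpha(x^0)\chi(x^1)$ with
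$\alpha,\chi\in C_c^\infty$, $\int\alpha=1$, and $\chi=1$ on a sufficiently large interval. Then
$[T_{0\nu}(f),A]=[P_\nu,A]$ on $\mathcal D$.
\item There is a finite constant $\kappa$ such that for all real $g\in C_c^\infty(\Rl^2)$,
\[
 T_{uu}(g^2)\ge-\kappa\int(\partial_ug)^2\,d^2x .
\]
The analogous bound holds for $T_{vv}$.
\end{enumerate}
\end{theorem}
\begin{proof}
For real $F\in C_c^\infty(\Rl^2)$, put $h_v(u)=\int_{-\infty}^uF(u',v)\,du'$ and
\[
 Q(F):=\frac12\int dv\;U(0,v)\,T(h_v)\,U(0,v)^* .
\]
Since $U(0,v)$ commutes with $P$, Prop.~\ref{T}~i) bounds $\pm Q(F)$ by a Schwartz norm of $F$
times $1+P$. So $Q$ extends to a form-valued tempered distribution. By the covariance of $T$, it
is translation covariant, and under boosts it has the same weight as $P$. Note that
$d^2x=\frac12du\,dv$, and that $\M(u,v)$ decreases in both arguments. Prop.~\ref{T}~ii) therefore
gives:
\begin{itemize}
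\item[$(*)$] If ${\rm supp}\,F\subset x+W_R$, then $Q(F)$ commutes with the smooth elements of
$\M(x)'$. If ${\rm supp}\,F\subset y-W_R$, then $Q(F)-P\int F\,d^2x$ commutes with the smooth
elements of $\M(y)$.
\end{itemize}
Apply the same construction to the reflected theory, reflect the test function, and subtract the
result from $\bar P\int F\,d^2x$. This gives a distribution $\bar Q$ which satisfies $(*)$ with
$\bar P$ in place of $P$. Then $Q_0=Q+\bar Q$ and $Q_1=Q-\bar Q$ form a covariant vector field,
which satisfies $(*)$ with $P_\nu$. We define
\[
 T_{0\nu}:=-\partial_1Q_\nu,\qquad T_{1\nu}:=-\partial_0Q_\nu .
\]
This is minus the Hodge dual of $dQ_\nu$, up to the choice of orientation, so i) holds.

The form bound in ii) is that of $Q_\nu$. Commutators with $H$ only replace $f$ by its time
derivatives. Hence $T_{\mu\nu}(f)$ is an operator mapping $\mathcal D$ into itself, continuously
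in $f$ \cite{FrH}. It is essentially self-adjoint by the commutator theorem
\cite[Thm.~X.36]{RS}. Let ${\rm supp}\,f\subset O=(x+W_R)\cap(y-W_R)$. Derivatives of $f$ have
integral zero. By $(*)$, $T_{\mu\nu}(f)$ thus commutes with the smooth elements of $\M(x)'$ and of
$\M(y)$. These elements preserve $\mathcal D$ and generate $\A(O)'$. So the closure of
$T_{\mu\nu}(f)$ is affiliated with $\A(O)$. Locality follows by a partition of unity.

For iii), write $T_{0\nu}(f)=Q_\nu(\alpha\chi')$. The function $\alpha\chi'$ is the sum of a part
with integral $1$, lying spacelike to the left of $O$, and a part lying spacelike to the right of
$O$. By $(*)$, the first part has the commutator $[P_\nu,A]$ with $A$, and the second commutes
with $A$.

Finally, $T_{uu}=-\partial_uQ$, so that
$T_{uu}(f)=\frac12\int dv\,U(0,v)T(f(\cdot,v))U(0,v)^*$. Now iv) follows from
Prop.~\ref{T}~iii) and from its counterpart in the reflected theory.
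\end{proof}

By Prop.~\ref{nuc}, the theorem applies to every massive theory with property (S) whose modular
nuclearity index $\nu(s)$ obeys a power-law bound. The following consequence does not need (S).

\begin{corollary}
In a massive theory with property (L), all light ray algebras $\A(a,b)$ are non-trivial.
\end{corollary}
\begin{proof}
If one of them is trivial, then all are, by covariance. They are then strongly additive, and
Section~\ref{sec3} applies, as it involves only this light ray. Let $\gamma$ be the identity near
$-\infty$, with a bump as its profile. The unitaries $U_\gamma^*e^{isP}U_\gamma e^{-isP}$ lie in
light ray algebras, so they are scalars. Hence $U_\gamma\Om$ is an eigenvector of $P$, and thus a
multiple of $\Om$. As $U_\gamma$ lies in a wedge algebra, it is a scalar. But it acts on a wedge
algebra further to the right as a non-zero translation, which is a contradiction.
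\end{proof}

Several questions remain. Thm.~\ref{main} provides Noether currents for the translations only. We
have not shown that $T_{\mu\nu}$ is symmetric, and hence have no current for the boosts. Property
(S) enters only through \eqref{irr}, but we cannot dispense with it. This excludes theories whose
light ray nets are Virasoro nets with $c>1$, which are not strongly additive \cite{BSM}. Property
(L) is expected whenever the short-distance limit is a conformal theory with finite central
charge $c$ \cite{CC,CH}, but we do not verify it in particular models here. In that situation one
expects $k=c/6$ and $\kappa=c/12\pi$. Whether $k=2\pi\kappa$ holds in general is open.

\footnotesize
\begin{thebibliography}{99}
\bibitem{Bo} H.-J.~Borchers, The CPT-theorem in two-dimensional theories of local observables,
Commun. Math. Phys. 143 (1992) 315.
\bibitem{BLM} H.~Bostelmann, G.~Lechner, G.~Morsella, Scaling limits of integrable quantum field
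theories, Rev. Math. Phys. 23 (2011) 1115.
\bibitem{BDL90} D.~Buchholz, C.~D'Antoni, R.~Longo, Nuclear maps and modular structures I,
J. Funct. Anal. 88 (1990) 233.
\bibitem{BDL86} D.~Buchholz, S.~Doplicher, R.~Longo, On Noether's theorem in quantum field theory,
Ann. Phys. 170 (1986) 1.
\bibitem{BH} D.~Buchholz, R.~Haag, The quest for understanding in relativistic quantum physics,
J. Math. Phys. 41 (2000) 3674.
\bibitem{BL} D.~Buchholz, G.~Lechner, Modular nuclearity and localization, Ann. Henri Poincar\'e 5
(2004) 1065.
\bibitem{BSM} D.~Buchholz, H.~Schulz-Mirbach, Haag duality in conformal quantum field theory,
Rev. Math. Phys. 2 (1990) 105.
\bibitem{CC} P.~Calabrese, J.~Cardy, Entanglement entropy and quantum field theory, J. Stat. Mech.
(2004) P06002.
\bibitem{CV} E.~Carlen, A.~Vershynina, Recovery map stability for the data processing inequality,
arXiv:1710.02409.
\bibitem{Ca} S.~Carpi, Quantum Noether's theorem and conformal field theory: a study of some
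models, Rev. Math. Phys. 11 (1999) 519.
\bibitem{CH} H.~Casini, M.~Huerta, A finite entanglement entropy and the $c$-theorem, Phys. Lett. B
600 (2004) 142.
\bibitem{Do} S.~Doplicher, Local aspects of superselection rules, Commun. Math. Phys. 85 (1982) 73.
\bibitem{FH} C.~Fewster, S.~Hollands, Quantum energy inequalities in two-dimensional conformal
field theory, Rev. Math. Phys. 17 (2005) 577.
\bibitem{Fl} \'E.~Flanagan, Quantum inequalities in two-dimensional Minkowski spacetime,
Phys. Rev. D 56 (1997) 4922.
\bibitem{FrH} K.~Fredenhagen, J.~Hertel, Local algebras of observables and pointlike localized
fields, Commun. Math. Phys. 80 (1981) 555.
\bibitem{GLW} D.~Guido, R.~Longo, H.-W.~Wiesbrock, Extensions of conformal nets and superselection
structures, Commun. Math. Phys. 192 (1998) 217.
\bibitem{HS} S.~Hollands, K.~Sanders, Entanglement measures and their properties in quantum field
theory, arXiv:1702.04924.
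\bibitem{KLLMS} I.~Kim, X.~Li, T.-C.~Lin, J.~McGreevy, B.~Shi, Chiral Virasoro algebra from a
single wavefunction, arXiv:2403.18410.
\bibitem{KF} J.~Kudler-Flam, Proof of the entropic $c$-theorem, arXiv:2610.40874.
\bibitem{LS} G.~Lechner, C.~Scotford, Deformations of half-sided modular inclusions and non-local
chiral field theories, Commun. Math. Phys. 391 (2022) 269.
\bibitem{LTU} R.~Longo, Y.~Tanimoto, Y.~Ueda, Free products in AQFT, Ann. Inst. Fourier 69 (2019)
1229.
\bibitem{MT} G.~Morsella, L.~Tomassini, From global symmetries to local currents: the free (scalar)
case in 4 dimensions, arXiv:0811.4760.
\bibitem{OP} M.~Ohya, D.~Petz, Quantum Entropy and Its Use, Springer, 1993.
\bibitem{Pe} D.~Petz, Monotonicity of quantum relative entropy revisited, Rev. Math. Phys. 15
(2003) 79.
\bibitem{Ra} R.~C.~Rashkov, The entropic $c$-theorem from modular theory, arXiv:2611.24396.
\bibitem{RS} M.~Reed, B.~Simon, Methods of Modern Mathematical Physics II, Academic Press, 1975.
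\bibitem{RvD} M.~Rieffel, A.~van Daele, A bounded operator approach to Tomita-Takesaki theory,
Pacific J. Math. 69 (1977) 187.
\bibitem{SW} B.~Schroer, H.-W.~Wiesbrock, Modular theory and geometry, arXiv:math-ph/9809003.
\bibitem{We} M.~Weiner, Conformal covariance and related properties of chiral QFT,
arXiv:math/0703336.
\end{thebibliography}

\end{document}
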